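\documentclass[10pt]{amsart}
\usepackage{amssymb,mathtools}
\usepackage{hyperref}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\ve}{\varepsilon}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dvp}{\operatorname{div}^{\pi}}
\newcommand{\sg}[1]{\Vert #1\Vert_{\mathrm{sg}}}
\newcommand{\br}[1]{[\![#1]\!]}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

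\title[Weak regularisation by the Brownian sheet]
{Davie type inequalities and weak regularisation by the Brownian sheet down to regularity $-3/2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 60H50; Secondary 60H15, 60G60}
\keywords{Brownian sheet, SDEs on the plane, stochastic wave equation, distributional drift, uniqueness in law}

\begin{document}

\begin{abstract}
We study the hyperbolic equation $\partial_s\partial_tX=b(X)+\partial_s\partial_tW$ with Brownian characteristic data, where $W$ is a Brownian sheet and $b$ is a distribution of Besov--H\"older regularity $\alpha$. For $\alpha>-3/2$ we prove uniqueness in law, in every dimension, among solutions that obey a Davie type inequality. We prove global existence for all scalar drifts and all gradient drifts. For systems the exponent cannot be lowered: below $-3/2$ the mollified solutions may diverge.
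\end{abstract}

\maketitle

\section{Introduction}

This paper has three aims, all of which concern the equation
\begin{align}\label{eq:main}
X_{s,t}=W_{s,t}+\int_1^s\int_1^tb(s',t',X_{s',t'})\,\dd t'\dd s',\qquad (s,t)\in\Pi:=[1,T]^2.
\end{align}
Here $T>1$ is arbitrary, $W$ is a $d$-dimensional Brownian sheet, and $b$ is a distribution of regularity $\alpha$ in the space variable. We first establish, for gradient drifts, Davie type inequalities along the solution itself, with constants that involve only a negative norm of $b$. We then prove that uniqueness in law holds for every drift with $\alpha>-3/2$, and that a solution exists when the drift is a time-independent gradient, hence for every time-independent scalar drift (see Theorem \ref{theo:main} and Corollary \ref{corol:scalar}). Lastly, we exhibit a class of systems for which $-3/2$ is the exact threshold (see Proposition \ref{prop:sharp}).

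Equation \eqref{eq:main} is the one-dimensional stochastic wave equation in characteristic coordinates, with Brownian data on the characteristics $s=1$ and $t=1$. By scaling, $\Pi$ may be replaced by $[a,T]^2$ for any $a>0$. Constant data $x_0$ on the axes are treated in Corollary \ref{corol:constant}, when the drift is not singular at $x_0$.

Davie \cite{Da07} and Catellier and Gubinelli \cite{CG16} traced regularisation by noise for ordinary differential equations to the smoothing effect of averaging along the noise. Bogso, Dieye and Menoukeu Pamen \cite{BDM21} proved Davie type inequalities for the Brownian sheet, with the purpose of finding out how irregular the drift of a hyperbolic equation may be. Path-by-path uniqueness was obtained under monotonicity conditions in \cite{BDM22,BMP22}, and strong well-posedness for bounded measurable drifts in \cite{BDMP22}. Integrable drifts with a fractional sheet are considered in \cite{BMP23}.

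Bechtold, Harang and Rana \cite{BHR24} developed a nonlinear Young theory in the plane, which allows random characteristic data (see also \cite{BHK23}). It asks the averaged field to have more than two derivatives, and it reaches distributional drifts for fields rougher than the Brownian ones. For the Cauchy problem with space-time white noise and general initial data, Masiero and Priola \cite{MP17} proved strong well-posedness for $\alpha>2/3$. Very recently Butkovsky, Gasteratos and Salins \cite{BGS26} obtained strong well-posedness for $\alpha>1/2$ and weak existence for $\alpha>0$. We know of no earlier well-posedness theorem for a wave equation driven by space-time white noise whose drift is not a function.

Let us explain where the exponent $-3/2$ stands. Averaging over both parameters of the sheet gains two derivatives. Hence $\alpha=-1$ is the natural limit of any method that relies on a Lipschitz averaged field. It corresponds to Davie's exponent $0$ for Brownian motion, below which pathwise uniqueness can fail \cite{HR26}. For Brownian motion, well-posedness in law persists half a derivative further \cite{FIR17,ZZ17}. Butkovsky and Mytnik \cite{BM24} proved the corresponding statement for fractional noise and for the stochastic heat equation. Our theorem is the hyperbolic counterpart of these results, and two new difficulties arise in its proof.

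The first is that, for $\alpha<-1$, the direct a priori estimates are superlinear: a large drift along one family of characteristics spoils the averaging along the other. We use instead an exact cancellation, by which the dynamics nearly preserves an explicit Gibbs measure on each characteristic (Lemma \ref{lem:duality}). It replaces the time reversal of the linear equation \cite{DaW02} used in \cite{BDM21}. We combine it with an exponential form of the Kipnis--Varadhan inequality, or It\^o trick \cite{KV86,GJ13}.

The second is that the wave operator does not damp errors. We follow the generalised coupling strategy of Kulik and Scheutzow \cite{KS20}, which was applied to wave equations with H\"older coefficients in \cite{Ha24} and to distributional drifts in \cite{BM24}. Our control acts on a hyperbolic cross of frequencies, through an adapted version of Smolyak's construction \cite{Sm63}. The necessary estimate (Proposition \ref{prop:weighted}) uses three martingale structures, one for each parameter and one for the wide past. It is in the spirit of stochastic sewing \cite{Le20} and of the conditional regularity of \cite{Ge23}, although no sewing lemma is needed.

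We now fix the setting. We write $z=(s,t)$, and $\preceq$ is the coordinatewise order. A rectangle $R$ has sides parallel to the axes, area $|R|$ and shorter side $w(R)$. The rectangular increment of $Z$ over $R$ is $Z(R)$. We set $\I u(z)=\int_{[0,z]\cap\Pi}u(z')\dd z'$, we abbreviate $f(z,X_z)$ to $f(X)$, and we put $X=W$ outside $\Pi$. The norm of $L^p(\Omega)$ is $\Vert\cdot\Vert_p$, and $p\geq2$ throughout.

\begin{defi}
Let $(\F_z)_{z\in[0,T]^2}$ be a non-decreasing family of $\sigma$-algebras, and set $\F^*_{s,t}=\F_{s,T}\vee\F_{T,t}$. A Brownian sheet $W$ is an $(\F_z)$-Brownian sheet if it is adapted and if, for each $z$, its increments over rectangles contained in $[z,(T,T)]$ are jointly independent of $\F^*_z$.
\end{defi}

The letters $\lambda,\mu,\nu$ denote elements of $\{1,2,4,\dots\}$. Fix a smooth $\chi:\R_+\to[0,1]$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Let $S_\lambda$ be the Fourier multiplier $\chi(|\cdot|/\lambda)$ in the space variable, and set $f_1=S_1f$ and $f_\mu=(S_\mu-S_{\mu/2})f$. The space $\C^\alpha$ consists of the measurable families $(f(z,\cdot))_{z\in\Pi}$ of tempered distributions such that
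\[
\Vert f\Vert_{\C^\alpha}=\sup_\mu\mu^\alpha\sup_{z,x}|f_\mu(z,x)|<\infty.
\]
Its time-independent elements form the Besov space $B^\alpha_{\infty,\infty}(\R^d)$.

A \emph{$\mu$-block} is a Borel function $f:\Pi\times\R^d\to[-1,1]$, continuous in $x$, whose spectrum in $x$ lies in the annulus of radii $\mu/2$ and $2\mu$ (in the ball of radius $2$ if $\mu=1$). If $(P_r)$ is the heat semigroup, every $\mu$-block satisfies (see \cite[Lemmas 2.1 and 2.4]{BCD11})
\begin{align}\label{eq:heat}
\Vert\nabla^kP_rf\Vert_\infty\leq C_k\mu^ke^{-c\mu^2r},\qquad k\geq0,\quad 0\leq r\leq T^2.
\end{align}

\begin{defi}\label{def:sol}
Let $b\in\C^\alpha$ be $\R^d$-valued, with $\alpha>-3/2$. A solution of \eqref{eq:main} is a pair formed by an $(\F_z)$-Brownian sheet $W$ and a continuous adapted process $X$ such that:
\begin{enumerate}
\item for each $p$ there is $C_p$ such that, for all $\mu$, all $\mu$-blocks $f$ and all rectangles $R\subset\Pi$,
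\begin{align}\label{eq:Davie}
\Big\Vert\int_Rf(X)\dd z\Big\Vert_p\leq C_p|R|^{1/2}\Big(\min\{\mu^{-2},\mu^{-1}w(R)^{1/2}\}+\mu^{-3/2}w(R)^{1/2}\Big);
\end{align}
\item for each $z\in[0,T]^2$, $\I[S_\lambda b(X)](z)\to X_z-W_z$ in probability as $\lambda\to\infty$.
\end{enumerate}
\end{defi}

The Davie type inequality \eqref{eq:Davie} plays the role of the Krylov estimate in the one-parameter theory \cite{ZZ17}. It is no restriction when $b$ is bounded. Indeed, it holds for $W$ by Proposition \ref{prop:Davie}, and hence for every classical weak solution by Girsanov's theorem.

Since the spaces $\C^\alpha$ are nested, we may and do write
\[
\alpha=-\tfrac32+\kappa,\qquad 0<\kappa<\tfrac12,\qquad\ve=\kappa/20.
\]
Constants implied by $\lesssim$ may depend on $d,T,\kappa,p$, on an upper bound for the norm of the drift or of its potential, and on the constants in \eqref{eq:Davie} when a solution is given. For $g\in\C^\alpha$, \eqref{eq:Davie} gives
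\begin{align}\label{eq:blocks}
\Big\Vert\int_Rg_\mu(X)\dd z\Big\Vert_p\lesssim\mu^{-\kappa}\Vert g\Vert_{\C^\alpha}|R|^{1/2}\min\big\{w(R)^{1/4},\ \mu^{-1/2}+w(R)^{1/2}\big\}.
\end{align}
Thus in Definition \ref{def:sol} one may replace $S_\lambda b$ by any bounded smooth functions converging to $b$ in some $\C^{\alpha'}$ with $\alpha'>-3/2$.

Three sections follow. In Section \ref{sec:Davie} we prove \eqref{eq:Davie} uniformly over smooth gradient drifts. In Section \ref{sec:weights} we deduce from \eqref{eq:Davie} an estimate for averaging operators with random weights. Section \ref{sec:main} contains the main theorem, its consequences and the counterexample.

\section{Davie type inequalities for gradient drifts}\label{sec:Davie}

\subsection{Additive functionals of a Brownian path}
Let $E=\{x\in C([0,T];\R^d):x_0=0\}$ and $H=L^2([0,T];\R^d)$. For $s\in[1,T]$ let $\gamma_s$ be the law of $W_{s,\cdot}$. A \emph{smooth functional} is a Fr\'echet smooth $F:E\to\R$ which, with all its derivatives, has polynomial growth. Its gradient $DF(x)\in H$ and its Laplacian are given by
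\[
\langle DF(x),h\rangle=F'(x)\Big[\int_0^\cdot h\Big],\qquad\Delta_HF(x)=\int F''(x)[y,y]\,\gamma_1(\dd y).
\]
A \emph{smooth vector field} $\xi$ is a finite sum of terms $F\,DG$ with $F,G$ smooth functionals. Its divergence is determined by
\[
\dv(F\,DG)=\langle DF,DG\rangle+F\big(\Delta_HG-s^{-1}G'(x)[x]\big),
\]
and it satisfies $\gamma_s(F\dv\xi)=-\gamma_s(\langle DF,\xi\rangle)$; see \cite[Chapter 1]{Nu06}. All these objects may depend piecewise continuously on $s$, and we often omit this dependence. Norms in $H$ and $H\otimes H$ are written $|\cdot|$, and
\[
\sg{F}=\sup_{1\leq s\leq T}\ \sup_{p\geq2}\ p^{-1/2}\big\Vert\,|F_s|\,\big\Vert_{L^p(\gamma_s)}.
\]

\begin{lemma}\label{lem:line}
Let $f$ be a $\mu$-block which is smooth in $z$, let $a\in L^2([1,T])$, and set $F_s(x)=\int_1^Ta(t)f(s,t,x_t)\dd t$. There is a smooth vector field $\xi=\xi[F]$, linear in $F$, such that $\dv\xi=F-\gamma_s(F)$ and
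\[
\mu\sg{F}+\sg{DF}+\mu^2\sg{\xi}+\mu\sg{D\xi}+\mu^2|\gamma_s(F)|\lesssim\Vert a\Vert_{L^2}.
\]
The same holds for $F_s(x)=f(s,t,x_t)$, $t\in[1,T]$, with $\mu$ in place of $\Vert a\Vert_{L^2}$.
\end{lemma}

\begin{proof}
Assume $\Vert a\Vert_{L^2}=1$. By the Clark--Ocone formula, $F=\gamma_s(F)+\int_0^T\vartheta_r\cdot\dd x_r$ under $\gamma_s$, where
\[
\vartheta_r=\int_{r\vee1}^Ta(t)\nabla P_{s(t-r)}f(s,t,x_r)\,\dd t.
\]
By \eqref{eq:heat} and Young's convolution inequality, $|\vartheta|\lesssim\mu^{-1}$ for every $x$. Also $|\gamma_s(F)|\lesssim e^{-c\mu^2}$, because $st\geq1$. Hence $\sg{F}\lesssim\mu^{-1}$, and only \eqref{eq:heat} has been used. The kernels $D_rF$ and $D^2_{r,r'}F$ are functionals of the same form, with $\nabla f$ or $\nabla^2f$ in place of $f$ and with $a$ restricted to a subinterval. Minkowski's inequality gives $\sg{DF}\lesssim1$ and $\sg{D^2F}\lesssim\mu$.

Let $(O_\tau)$ be the Ornstein--Uhlenbeck semigroup of $\gamma_s$, whose generator is $s\dv D$. By Mehler's formula, $O_\tau F$ is obtained from $F$ on replacing $f$ by
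\[
f^\tau(s,t,y)=P_{st(1-e^{-2\tau})}f(s,t,e^{-\tau}y).
\]
For $\tau\leq1$, $f^\tau$ satisfies \eqref{eq:heat} with an additional factor $e^{-c\mu^2\tau}$, after a change of $c$. For $\tau\geq1$ and $k\geq1$ we have $\Vert\nabla^kf^\tau\Vert_\infty\lesssim e^{-\tau-c\mu^2}$. Therefore $\xi=-s\int_0^\infty DO_\tau F\,\dd\tau$ has the required properties. For $F=f(s,t,x_t)$ the same argument applies, starting from $|D^kF|\lesssim\mu^k$.
\end{proof}

\subsection{A Gibbs measure on the characteristics}
In the rest of this section
\begin{align}\label{eq:V}
b=-\nabla V,\qquad V(s,t,x)=v\big((st)^{-\theta}x\big),\qquad v\in B^{\alpha+1}_{\infty,\infty}(\R^d),\quad\theta\in\{0,\tfrac12\}.
\end{align}
The value $\theta=1/2$ serves for the damped wave equation. We assume in this section that $v$ has compact spectrum. Then \eqref{eq:main} has a unique classical strong solution $X$, and all sums over the blocks of $V$ are finite. Constants depend on $v$ only through a bound for its Besov norm. In particular $\Vert V_\mu\Vert_\infty\lesssim\mu^{1/2-\kappa}$.

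The process $\bX_s=X_{s,\cdot}$ is a Markov process in $E$. Its law at $s=1$ is $\gamma_1$, and its generator is
\[
\cL_sF=\tfrac12\Delta_HF+\langle\beta,DF\rangle,\qquad\beta_t=-\mathbf 1_{[1,T]}(t)\nabla V(s,t,x_t).
\]
Define
\[
U_s(x)=\int_1^TV(s,t,x_t)\frac{\dd t}{t},\qquad\pi_s=e^{-U_s}\gamma_s,\qquad\dvp\xi=\dv\xi-\langle DU,\xi\rangle,
\]
so that $\pi_s(F\dvp\xi)=-\pi_s(\langle DF,\xi\rangle)$. We write $U_\mu$ for the functional $U$ with $V_\mu$ in place of $V$.

\begin{lemma}\label{lem:duality}
For every smooth functional $F$ independent of $s$,
\[
\frac{\dd}{\dd s}\pi_s(F)=\pi_s(\cL_sF+\cR_sF),
\]
where
\[
\cR_s(x)=\frac1s\Big\{V(s,T,x_T)-V(s,1,x_1)-(1-2\theta)\,U_s'(x)[x]\Big\}.
\]
\end{lemma}

\begin{proof}
Put $A=s^{-1}U'(x)[x]$. Then $\partial_sU=-\theta A$, $\Delta_HU=\int_1^T\Delta V(s,t,x_t)\dd t$, and
\begin{align}\label{eq:divDU}
\dvp DU=\Delta_HU-A-|DU|^2.
\end{align}
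Apply $\frac{\dd}{\dd s}\gamma_s(G)=\gamma_s(\partial_sG+\frac12\Delta_HG)$ to $G=Fe^{-U}$, and integrate the term $\langle DF,DU\rangle$ by parts using \eqref{eq:divDU}. This gives
\begin{align}\label{eq:dual1}
\frac{\dd}{\dd s}\pi_s(F)=\pi_s\Big(\tfrac12\Delta_HF+F\big\{\tfrac12\Delta_HU-\tfrac12|DU|^2-(1-\theta)A\big\}\Big).
\end{align}
Since $\beta$ is adapted in $t$, Gaussian integration by parts also gives
\begin{align}\label{eq:dual2}
\pi_s(\langle\beta,DF\rangle)=\pi_s\Big(F\Big\{\frac1s\int_0^T\beta_t\cdot\dd x_t+\langle\beta,DU\rangle\Big\}\Big).
\end{align}
By It\^o's formula,
\[
\frac1s\int_0^T\beta_t\cdot\dd x_t=\tfrac12\Delta_HU-\theta A-\frac1s\{V(s,T,x_T)-V(s,1,x_1)\}.
\]
Moreover $D_tU=\int_{t\vee1}^T\nabla V(s,r,x_r)\,\dd r/r$. Thus $\beta_t=t\,\partial_tD_tU$ and $D_TU=0$, whence
\[
\langle\beta,DU\rangle=\frac12\int_0^Tt\,\partial_t|D_tU|^2\dd t=-\tfrac12|DU|^2.
\]
When \eqref{eq:dual2} is subtracted from \eqref{eq:dual1}, the two singular terms $\Delta_HU$ and $|DU|^2$ cancel, and the claim follows.
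\end{proof}

We next write $\cR$ as a divergence, up to an error which has an exponential moment.

\begin{lemma}\label{lem:decomp}
There are a measurable function $K_s(x)\geq1$ with $\sg K\lesssim1$, a smooth vector field $\Xi$, and smooth functionals $0<\omega_\mu\lesssim1$ such that
\begin{align}\label{eq:Xi}
|\Xi|^2+|\cR-\dvp\Xi|\lesssim K^2,
\end{align}
and, for every $\mu$ and every smooth vector field $\xi$,
\begin{align}\label{eq:omega}
|\dvp(\omega_\mu\xi)-\dv\xi|\lesssim\mu^{-1/2}K|\dv\xi|+(\mu^{1/2}K+K^2)|\xi|.
\end{align}
\end{lemma}

\begin{proof}
Fix a bounded smooth $\zeta$ with $\zeta(y)=y$ for $|y|\leq1$, with $0\leq\zeta'\leq1$, and with $\zeta'$ compactly supported.

\emph{Step 1: the unbounded factor in $U'(x)[x]$.} Let $(h_n)_{n\geq1}$ be the Haar basis of $H$, ordered by generation, and let $e_n=\int_0^\cdot h_n$. Then $x=\sum_nc_n(x)e_n$. The $c_n$ are continuous linear forms with $Dc_n=h_n$, and under $\gamma_s$ they are independent centred Gaussian variables of variance $s$. We have
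\begin{align}\label{eq:Schauder}
\Vert e_n\Vert_{L^2}\lesssim\frac1n,\qquad\Big\Vert\sum_{n>m}y_ne_n\Big\Vert_\infty\lesssim m^{\ve-1/2}\sup_nn^{-\ve}|y_n|.
\end{align}
Set $M=\sum_nc_n^2\mathbf 1_{\{|c_n|>n^\ve\}}$. By independence,
\[
\gamma_s(e^{M/4T})\leq\prod_n\big(1+Ce^{-n^{2\ve}/8T}\big)\lesssim1.
\]
By \eqref{eq:Schauder} we can choose $n_0$, depending on $v$, such that $|U'(x)[\sum_{n>n_0}c_ne_n]|\leq1+\sqrt M$. No constant below depends on $n_0$. Put
\[
\bar c_n=n^\ve\zeta(n^{-\ve}c_n),\qquad\eta_0=\sum_{n\leq n_0}(c_n-\bar c_n)h_n,\qquad F_{n\mu}=\int_1^Te_n(t)\cdot\nabla V_\mu(s,t,x_t)\frac{\dd t}t.
\]
Then $|\eta_0|^2+|\dv\eta_0|\lesssim M$. Let $\sum'_n$ denote the sum over $n\leq n_0\wedge\mu^{10}$. We have
\[
U'(x)[x]=\langle DU,\eta_0\rangle+\sum_\mu{\sum_n}'\,\bar c_nF_{n\mu}+O(1+\sqrt M),
\]
because by \eqref{eq:Schauder} the terms with $\mu^{10}<n\leq n_0$ contribute $O(\sum_\mu\mu^{3/2+10\ve-5})$. Define
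\[
\xi_\mu=\frac1s\Big\{\xi[V_\mu(s,T,x_T)]-\xi[V_\mu(s,1,x_1)]-(1-2\theta){\sum_n}'\,\bar c_n\,\xi[F_{n\mu}]\Big\}.
\]
We have $|\bar c_n|\lesssim n^\ve$, $|D\bar c_n|\leq1$ and $\sum'_nn^{\ve-1}\lesssim\mu^{10\ve}$. Lemma \ref{lem:line} therefore shows that
\[
k_\mu:=\mu|U_\mu|+|DU_\mu|+\mu|\xi_\mu|+|D\xi_\mu|+|\dv\xi_\mu|
\]
satisfies $\sg{k_\mu}\lesssim\mu^{1/2-\kappa+10\ve}$. It also shows that $r=\sum_\mu\sum'_n|\xi[F_{n\mu}]|$ satisfies $\sg r\lesssim1$. Since $-\langle DU,\eta_0\rangle=\dvp\eta_0-\dv\eta_0$, we obtain
\begin{align}\label{eq:Rsplit}
\cR=\frac{1-2\theta}s\dvp\eta_0+\sum_\mu\dv\xi_\mu+O(1+M+r).
\end{align}
We take $K=1+\sqrt M+r+\sum_\mu\mu^{\ve-1/2}k_\mu$. Then $\sg K\lesssim1$ and $k_\mu\leq\mu^{1/2-\ve}K$.

\emph{Step 2: proof of \eqref{eq:omega}.} Let $\omega_\mu=\exp\big(\sum_{\nu>\mu}\nu^{-\ve}\zeta(\nu^\ve U_\nu)\big)$. Then $\omega_\mu\lesssim1$ and $|\omega_\mu-1|\lesssim\mu^{-1/2}K$. As $\nu^\ve|U_\nu|\leq\nu^{-1/2}K$, we have $\zeta'(\nu^\ve U_\nu)=1$ for $\nu\geq K^2$. Hence
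\[
|D\omega_\mu-\omega_\mu DU|\lesssim\sum_{\nu\leq\mu\vee K^2}|DU_\nu|\lesssim\mu^{1/2}K+K^2.
\]
It remains to use $\dvp(\omega_\mu\xi)=\omega_\mu\dv\xi+\langle D\omega_\mu-\omega_\mu DU,\xi\rangle$.

\emph{Step 3: proof of \eqref{eq:Xi}.} Let $\tilde\xi_\mu=\chi(\mu^{2\ve}|\xi_\mu|^2)\xi_\mu$, so that $|\tilde\xi_\mu|\leq\mu^{-\ve}\min\{2,\mu^{-1/2}K\}$. The cut-off is inactive when $\mu>K^2$. Therefore
\[
|\dv\tilde\xi_\mu-\dv\xi_\mu|\lesssim(|\dv\xi_\mu|+|D\xi_\mu|)\mathbf 1_{\{\mu\leq K^2\}}\leq\mu^{-\ve}K^2,
\]
and also $|\dv\tilde\xi_\mu|\lesssim\mu^{1/2-\ve}K$. By \eqref{eq:omega}, $|\dvp(\omega_\mu\tilde\xi_\mu)-\dv\tilde\xi_\mu|\lesssim\mu^{-\ve}K^2$. In view of \eqref{eq:Rsplit}, the vector field $\Xi=s^{-1}(1-2\theta)\eta_0+\sum_\mu\omega_\mu\tilde\xi_\mu$ satisfies \eqref{eq:Xi}.
\end{proof}

\subsection{Estimates along the solution}

\begin{prop}\label{prop:transfer}
There is an exponent $1\leq q\lesssim1$ such that, for every Borel function $G$ on $E$, every $s\in[1,T]$ and every smooth vector field $\eta$,
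\begin{align}
\Vert G(\bX_s)\Vert_p&\lesssim\Vert G\Vert_{L^{qp}(\gamma_s)},\label{eq:tr1}\\
\Big\Vert\int_1^T\dvp\eta_s(\bX_s)\,\dd s\Big\Vert_p&\lesssim\Big(\int_1^T\Vert\eta_s\Vert^2_{L^{qp}(\gamma_s)}\dd s\Big)^{1/2}.\label{eq:tr2}
\end{align}
\end{prop}

\begin{proof}
Let $\E^{s_0}$ refer to the process $\bX$ started at time $s_0$ with law $\gamma_{s_0}$. We first show that there is $C_0\lesssim1$ such that, for $s_0\leq S\leq T$ and $G\geq0$,
\begin{align}\label{eq:FK}
\E^{s_0}\Big[\exp\Big(\int_{s_0}^S\big(\tfrac12\dvp\eta-|\eta|^2-C_0K^2\big)(\bX_s)\dd s\Big)G(\bX_S)\Big]\lesssim\Vert G\Vert_{L^4(\gamma_S)}.
\end{align}
Put $\xi=\eta-\Xi$ and $\Psi_0=\frac12(\cR+\dvp\xi-|\xi|^2)$. Let $\Psi\leq\Psi_0$ be a smooth truncation of $\Psi_0$ that is bounded above, and let $G$ be a bounded smooth functional. The flow of $\bX$ is pathwise smooth, with bounded derivatives. Hence
\[
u_s(x)=\E\big[e^{\int_s^S\Psi_r(\bX_r)\dd r}G(\bX_S)\,\big|\,\bX_s=x\big]
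\]
is a smooth functional, and it solves $\partial_su+\cL u+\Psi u=0$. By Lemma \ref{lem:duality},
\begin{align*}
\frac{\dd}{\dd s}\pi_s(u_s^2)&=\pi_s\big(|Du|^2+(\cR-2\Psi)u^2\big)\\
&\geq\pi_s\big(|Du|^2-u^2\dvp\xi+u^2|\xi|^2\big)=\pi_s\big(|Du+u\xi|^2\big)\geq0.
\end{align*}
Since $\sg U\lesssim1$, the Cauchy--Schwarz inequality gives
\[
\gamma_{s_0}(u_{s_0})\lesssim\pi_{s_0}(u_{s_0}^2)^{1/2}\leq\pi_S(G^2)^{1/2}\lesssim\Vert G\Vert_{L^4(\gamma_S)}.
\]
This extends to Borel $G\geq0$ by density, and to $\Psi=\Psi_0$ by Fatou's lemma. By \eqref{eq:Xi}, $\Psi_0\geq\frac12\dvp\eta-|\eta|^2-C_0K^2$. This proves \eqref{eq:FK}.

We now remove the term $K^2$ on a short interval $[s_0,s_0+h]\subset[1,T]$. Let $J=\int_{s_0}^{s_0+h}K_s^2(\bX_s)\dd s$, which is a.s.\ finite by Girsanov's theorem. Choose $c_0>0$ with $\gamma_s(e^{4c_0K^2})\lesssim1$. Taking $\eta=0$ and $G=e^{c_0K_S^2}$ in \eqref{eq:FK}, we get
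\[
\E^{s_0}\exp\big(c_0K_S^2(\bX_S)-C_0J\big)\lesssim1,\qquad S\in[s_0,s_0+h].
\]
Averaging over $S$ and using Jensen's inequality gives $\E^{s_0}\exp((c_0/h-C_0)J)\lesssim1$. Thus $\E^{s_0}e^{C_0J}\lesssim1$ whenever $h\leq c_0/(2C_0)$.

For such $h$ and $S\leq s_0+h$, set $A=\int_{s_0}^S\dvp\eta(\bX_s)\dd s$ and $B^2=\int_{s_0}^S|\eta(\bX_s)|^2\dd s$. Apply \eqref{eq:FK} to $a\eta$ and $G^2$, with $a\in\R$. By the Cauchy--Schwarz inequality,
\[
\E^{s_0}\big[e^{aA/4-a^2B^2/2}G(\bX_S)\big]\lesssim\Vert G\Vert_{L^8(\gamma_S)}.
\]
The choice $a=0$ gives \eqref{eq:tr1} under $\E^{s_0}$, with $q=8$. The choice $G=1$, $a=\pm1/4$ gives
\[
\Pb^{s_0}(|A|>y)\lesssim e^{-y/32}+\Pb^{s_0}(B^2>y).
\]
Normalising $\eta$ so that $\Vert B\Vert_{3p}=1$, we deduce that $\Vert A\Vert_p\lesssim\Vert B\Vert_{3p}$ under $\E^{s_0}$. With Minkowski's inequality, this gives \eqref{eq:tr2} on the short interval under $\E^{s_0}$, with $q=24$.

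Finally, cut $[1,T]$ into a bounded number of short intervals $[s_k,s_{k+1}]$, $k\geq0$. Suppose that $\E G(\bX_{s_k})\lesssim\Vert G\Vert_{L^{8^k}(\gamma_{s_k})}$ for $G\geq0$, as is the case for $k=0$. By the Markov property and Jensen's inequality, every functional $\Phi\geq0$ of $(\bX_s)_{s\geq s_k}$ satisfies
\[
\E\Phi\lesssim\big(\E^{s_k}\Phi^{8^k}\big)^{8^{-k}}.
\]
This transfers both estimates to $\E$ on $[s_k,s_{k+1}]$, and it yields the hypothesis for $k+1$.
\end{proof}

\begin{prop}\label{prop:Davie}
The solution $X$ satisfies \eqref{eq:Davie}, with constants that depend on $v$ only through a bound for its norm in $B^{\alpha+1}_{\infty,\infty}$.
\end{prop}

\begin{proof}
Let $R=I\times J$. The equation is symmetric in $s$ and $t$, so we may assume that $w(R)=|I|$. By mollification in $z$ and dominated convergence, we may assume that $f$ is smooth in $z$. Let $F_s(x)=\int_Jf(s,t,x_t)\dd t$. Lemma \ref{lem:line} and \eqref{eq:tr1} give
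\[
\Big\Vert\int_Rf(X)\dd z\Big\Vert_p\lesssim\mu^{-1}|I|\,|J|^{1/2}.
\]
Next let $\eta_s=\mathbf 1_I(s)\,\omega_\mu\,\xi[F_s]$. By Lemma \ref{lem:line} and \eqref{eq:omega}, for $s\in I$,
\[
\Vert\eta_s\Vert_{L^{qp}(\gamma_s)}\lesssim\mu^{-2}|J|^{1/2},\qquad\Vert F_s-\dvp\eta_s\Vert_{L^{qp}(\gamma_s)}\lesssim\mu^{-3/2}|J|^{1/2}.
\]
Proposition \ref{prop:transfer} then yields
\[
\Big\Vert\int_Rf(X)\dd z\Big\Vert_p\lesssim\mu^{-2}|R|^{1/2}+\mu^{-3/2}|I|\,|J|^{1/2}.
\]
Since $|I|\,|J|^{1/2}=|R|^{1/2}w(R)^{1/2}$, the two bounds together give \eqref{eq:Davie}.
\end{proof}

\section{Averaging operators with random weights}\label{sec:weights}

In this section $b\in\C^\alpha$ is arbitrary, $(W,X)$ is a solution, and $\phi=X-W$. By \eqref{eq:blocks},
\begin{align}\label{eq:phi}
\phi(R)=\sum_\mu\int_{R\cap\Pi}b_\mu(X)\dd z\quad\text{in }L^p,\qquad\Vert\phi(R)\Vert_p\lesssim|R|^{1/2}w(R)^{1/4}.
\end{align}
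A \emph{field} is a continuous adapted process on $[0,T]^2$ which equals a deterministic constant on the axes. It is extended by that constant to negative coordinates. We set
\[
\br Z_p=\sup_R|R|^{-1/2}\Vert Z(R)\Vert_p,\qquad\rho_\mu=\mu^{\ve-1},\qquad\ell_\mu=\rho_\mu^2.
\]

We use the following form of Burkholder's inequality. If $A_1,\dots,A_{k-1}$ are $\mathcal G_k$-measurable for each $k$, then
\begin{align}\label{eq:B1}
\Big\Vert\sum_kA_k\Big\Vert_p\lesssim\Big(\sum_k\Vert A_k\Vert_p^2\Big)^{1/2}+\sum_k\Vert\E[A_k|\mathcal G_k]\Vert_p.
\end{align}
The $\sigma$-algebras $\mathcal G_k$ need not increase, since one can centre $A_k$ with respect to $\sigma(A_1,\dots,A_{k-1})\subset\mathcal G_k$. Now let $(G_r)_{r\in J}$ be adapted to a filtration $(\mathcal G_r)$, where $J$ is an interval. Summing along progressions of step $\ell$ gives
\begin{align}\label{eq:B2}
\Big\Vert\int_JG_r\dd r\Big\Vert_p\lesssim\sqrt{\ell|J|}\,\sup_r\Vert G_r\Vert_p+|J|\sup_r\Vert\E[G_r|\mathcal G_{r-\ell}]\Vert_p,
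\end{align}
the case $|J|\leq\ell$ being trivial.

\subsection{Estimates on small squares}
Let $\ell,\rho\in(0,1]$, and let $\underline z\preceq\bar z\preceq\underline z+(2\rho,2\rho)$ be points of $[0,T]^2$. Put $\tau_1Z_{s,t}=Z_{s-\ell,t}$, $\tau_2Z_{s,t}=Z_{s,t-\ell}$ and $\delta_i=1-\tau_i$. Define
\begin{align*}
[Z]_p&=\sup_{z\preceq\bar z}\Big\{\sqrt{\rho/\ell}\,\big(\Vert\delta_1Z_z\Vert_p+\Vert\delta_2Z_z\Vert_p\big)+(\rho/\ell)\Vert\delta_1\delta_2Z_z\Vert_p\Big\},\\
\tn Z_p&=\sup_{z\preceq\bar z}\Vert Z_z\Vert_p+[Z]_p.
\end{align*}
The discrete Leibniz rule and \eqref{eq:phi} give
\begin{align}\label{eq:norms}
\tn{ZZ'}_p\lesssim\tn Z_{2p}\tn{Z'}_{2p},\qquad[Z]_p\lesssim\rho^{1/2}\br Z_p,\qquad[\phi]_p\lesssim\rho^{1/2}\ell^{1/4}.
\end{align}
If a field $Z$ vanishes outside $\{z\succeq\underline z\}$, then, whatever the value of $\ell$,
\begin{align}\label{eq:corner}
\tn Z_p\lesssim\rho\sup_{R\subset[\underline z,\bar z]}|R|^{-1/2}\Vert Z(R)\Vert_p.
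\end{align}

\begin{lemma}\label{lem:local}
Let $f$ be a $\mu$-block and let $\psi,Z$ be fields. Take $\ell=\ell_\mu$ and any $\rho\in(0,1]$. For every rectangle $R\subset[\underline z,\bar z]\cap\Pi$,
\[
\Big\Vert\int_Rf(W+\psi)Z\,\dd z\Big\Vert_p\lesssim\ell_\mu|R|^{1/2}\big(1+\mu[\psi]_{3p}\big)^2\tn Z_{3p}.
\]
\end{lemma}

\begin{proof}
Put $a=(1+\mu[\psi]_{3p})^2\tn Z_{3p}$ and $G(z,z')=f(z,W_z+\psi_{z'})Z_{z'}$. Let $\tau_i,\delta_i$ act on $z'$ only, and then set $z'=z$. The integrand equals
\[
\tau_1\tau_2G+\tau_1\delta_2G+\delta_1\tau_2G+\delta_1\delta_2G.
\]
All four terms are adapted. Since $|\nabla^kf|\lesssim\mu^k$, Taylor's formula and H\"older's inequality bound their $L^p$ norms by constant multiples of $a$, $a\sqrt{\ell/\rho}$, $a\sqrt{\ell/\rho}$ and $a\ell/\rho$ respectively.

In a term containing $\tau_1$, the values of $\psi$ and $Z$ are $\F_{s-\ell,T}$-measurable. The increment $W_{s,t}-W_{s-\ell,t}$ is independent of that $\sigma$-algebra and has variance at least $\ell$. By \eqref{eq:heat}, the conditional expectation of such a term given $\F_{s-\ell,T}$ has $L^p$ norm $\lesssim e^{-c\mu^{2\ve}}a\lesssim\ell a$. The same holds for $\tau_2$ and $\F_{T,t-\ell}$.

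Let $r_1,r_2\leq2\rho$ be the sides of $R$. We apply \eqref{eq:B2} in $t$ and then in $s$ to the first term, in $s$ to the second, and in $t$ to the third. The fourth is integrated directly. The total is at most a constant times
\[
a\Big(\sqrt{\ell r_1}\sqrt{\ell r_2}+\sqrt{\ell r_1}\,r_2\sqrt{\ell/\rho}+r_1\sqrt{\ell r_2}\sqrt{\ell/\rho}+r_1r_2\,\ell/\rho\Big)\lesssim a\,\ell\,|R|^{1/2}.\qedhere
\]
\end{proof}

For a field $Z$, set $Z^\flat_z=Z_z-Z([\underline z,z])$ if $z\succeq\underline z$, and $Z^\flat_z=Z_z$ otherwise. Then $Z^\flat$ is an $\F^*_{\underline z}$-measurable field, and \eqref{eq:corner} gives
\begin{align}\label{eq:flat}
\tn{Z-Z^\flat}_p\lesssim\rho\br Z_p.
\end{align}
The drift $\phi$ can be predicted from $\F^*_{\underline z}$ with better accuracy.

\begin{lemma}\label{lem:predict}
Let $\rho=\rho_\mu$. There is an $\F^*_{\underline z}$-measurable field $\phi^*$ such that $\tn{\phi-\phi^*}_p\lesssim\rho^{3/2}$ for all $p$ and $\ell$.
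\end{lemma}

\begin{proof}
Take $\phi^*=\phi^\flat+\I[\mathbf 1_{\{\cdot\succeq\underline z\}}S_\mu b(X^\flat)]$ and put $Z=X-X^\flat$. For $R\subset[\underline z,\bar z]\cap\Pi$,
\[
(\phi-\phi^*)(R)=\sum_{\nu>\mu}\int_Rb_\nu(X)\dd z+\sum_{\nu\leq\mu}\int_0^1\int_R\nabla b_\nu(W+\phi-rZ)Z\,\dd z\,\dd r.
\]
By \eqref{eq:blocks}, the first sum has $L^p$ norm $\lesssim\rho^{1/2}|R|^{1/2}$.

For the term of index $\nu\leq\mu$ we apply Lemma \ref{lem:local} with $\ell=\ell_\nu$ and $\rho=\rho_\mu\leq\rho_\nu$. By \eqref{eq:flat} and \eqref{eq:norms}, $\tn Z_{3p}\lesssim\rho$ and $\nu[\phi-rZ]_{3p}\lesssim\nu\rho_\nu=\nu^\ve$. Since $\Vert\nabla b_\nu\Vert_\infty\lesssim\nu^{5/2-\kappa}$, the second sum has $L^p$ norm at most a constant times
\[
\sum_{\nu\leq\mu}\nu^{1/2-\kappa+4\ve}\rho\,|R|^{1/2}\lesssim\rho^{1/2}|R|^{1/2}.
\]
We conclude by \eqref{eq:corner}.
\end{proof}

\subsection{Estimates on arbitrary rectangles}

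\begin{prop}\label{prop:weighted}
Let $f$ be a $\mu$-block, and let $Y,Z$ be fields with $\br Y_p\lesssim\mu^{-1/2}$ for all $p$. For every rectangle $R\subset\Pi$,
\[
\Big\Vert\int_Rf(X+Y)Z\,\dd z\Big\Vert_p\lesssim\mu^{6\ve-2}\big(|R|^{1/2}+\mu^{1/2}|R|\big)\Big(\sup_z\Vert Z_z\Vert_{6p}+\mu^{-1/2}\br Z_{6p}\Big).
\]
\end{prop}

\begin{proof}
Let $\rho=\rho_\mu$, $\ell=\ell_\mu$, $\psi=\phi+Y$ and $a=\sup_z\Vert Z_z\Vert_{6p}+\rho^{1/2}\br Z_{6p}$. Cut $\Pi$ into cells $Q$ by the grid of mesh $\rho$ based at $(1,1)$, and set $A_Q=\int_{R\cap Q}f(W+\psi)Z\,\dd z$. For a given $Q$, let $\bar z$ be its upper right corner, and let $\underline z$ be its lower left corner minus $(\rho,\rho)$. By \eqref{eq:norms}, $\mu[\psi]_{3p}\lesssim\mu^\ve$ and $\tn Z_{6p}\lesssim a$. Lemma \ref{lem:local} gives
\begin{align}\label{eq:AQ}
\Vert A_Q\Vert_p\lesssim\mu^{4\ve-2}|R\cap Q|^{1/2}a.
\end{align}

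Let $\psi^*=\phi^*+Y^\flat$. By Lemma \ref{lem:predict} and \eqref{eq:flat},
\[
\tn{\psi-\psi^*}_{6p}\lesssim\rho^{3/2},\qquad\tn{Z-Z^\flat}_{6p}\lesssim\rho^{1/2}a.
\]
We decompose the integrand as
\begin{align*}
f(W+\psi)Z={}&f(W+\psi^*)Z^\flat+f(W+\psi^*)(Z-Z^\flat)\\
&+\int_0^1\nabla f\big(W+\psi^*+r(\psi-\psi^*)\big)\cdot(\psi-\psi^*)Z\,\dd r.
\end{align*}
For $z\in Q$, the variable $W_z-W_z^\flat$ is independent of $\F^*_{\underline z}$ and has variance at least $\rho^2$. Hence the conditional expectation of the first term given $\F^*_{\underline z}$ has $L^p$ norm $\lesssim e^{-c\mu^{2\ve}}a$. We apply Lemma \ref{lem:local} to the other two terms. Since $\mu\rho^{3/2}=\mu^\ve\rho^{1/2}$, we obtain
\begin{align}\label{eq:EAQ}
\Vert\E[A_Q|\F^*_{\underline z}]\Vert_p\lesssim\mu^{5\ve-2}\rho^{1/2}|R\cap Q|^{1/2}a.
\end{align}

Split the cells into four classes according to the parities of their two indices, and order each class lexicographically. A cell $Q'$ that precedes $Q$ in its class lies entirely to the left of $\underline z$ or entirely below it. Thus $A_{Q'}$ is $\F^*_{\underline z}$-measurable, and \eqref{eq:B1} applies in each class. If $n$ cells meet $R$, then $\rho n\lesssim1+\mu|R|$ and $\sum_Q|R\cap Q|^{1/2}\leq(n|R|)^{1/2}$. By \eqref{eq:AQ} and \eqref{eq:EAQ},
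\[
\Big\Vert\sum_QA_Q\Big\Vert_p\lesssim\mu^{5\ve-2}|R|^{1/2}\big(1+\sqrt{\rho n}\big)a.
\]
The result follows because $\rho^{1/2}\leq\mu^{\ve-1/2}$.
\end{proof}

\section{Weak regularisation by the Brownian sheet}\label{sec:main}

\subsection{Existence and uniqueness in law}
Let $X^\lambda$ be the classical solution of \eqref{eq:main} with drift $S_\lambda b$. We write $\mathsf d$ for the bounded Lipschitz distance between laws on $C([0,T]^2;\R^{2d})$. Our main result is the following.

\begin{theorem}\label{theo:main}
Let $d\geq1$, $T>1$ and $\alpha=-3/2+\kappa$ with $0<\kappa<1/2$.
\begin{enumerate}
\item For every $b\in\C^\alpha$, every solution of \eqref{eq:main} satisfies
\[
\mathsf d\big((W,X),(W,X^\lambda)\big)\lesssim\lambda^{-\kappa/2}.
\]
In particular, any two solutions $(W,X)$ have the same law.
\item Let $b=-\nabla V+b^0$, where $b^0$ is bounded and Borel, and where $V(s,t,x)=v((st)^{-\theta}x)$ with $v\in B^{\alpha+1}_{\infty,\infty}(\R^d)$ and $\theta\in\{0,1/2\}$. Then \eqref{eq:main} has a solution. When $v$ and $b^0$ range over bounded sets, the solutions for two such drifts $b,\tilde b$ satisfy
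\[
\mathsf d\big((W,X),(W,\tilde X)\big)\lesssim\Vert b-\tilde b\Vert_{\C^\alpha}^{\kappa/(3+\kappa)}.
\]
\end{enumerate}
\end{theorem}

\begin{remark}
No smallness of $b$ or $T$ is assumed. The theorem covers $b=\delta_0$ and $b=\mathrm{p.v.}\,\mathrm{sgn}(x)|x|^{-a}$ with $1\leq a<3/2$ when $d=1$, and $b=\pm\nabla|x|^{-a}$ with $0<a<1/2$ for all $d$. We make no claim about pathwise uniqueness, about the endpoint $\alpha=-3/2$, or about existence for general non-gradient drifts.
\end{remark}

\begin{corollary}\label{corol:scalar}
Let $d=1$ and let $b\in B^\alpha_{\infty,\infty}(\R)$ be arbitrary, with $\alpha>-3/2$. Then \eqref{eq:main} has a solution, which is unique in law. It is the limit in law of the classical solutions along any sequence of bounded Lipschitz drifts converging to $b$ in some $B^{\alpha'}_{\infty,\infty}$, $\alpha'>-3/2$. The same holds for the damped wave equation
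\[
\big(\partial_\sigma+\tfrac12\big)\big(\partial_\tau+\tfrac12\big)u=b(u)+\text{white noise}
\]
with stationary Ornstein--Uhlenbeck data on the axes, understood through the change of variables $u(\sigma,\tau)=e^{-(\sigma+\tau)/2}X_{e^\sigma,e^\tau}$.
\end{corollary}

The next corollary concerns the boundary condition of \cite{BDM21}.

\begin{corollary}\label{corol:constant}
Let $b=-\nabla v+b^0$ be time-independent and as in Theorem \ref{theo:main} (2). Suppose that $b$ is a bounded function near $x_0$. Let $b^n=b*p_n$, where $p_n=n^dp_1(n\,\cdot)$ and $p_1$ is a smooth compactly supported probability density. Then the solutions of
\[
X^n_{s,t}=x_0+W_{s,t}+\int_0^s\int_0^tb^n(X^n_{s',t'})\,\dd t'\dd s'
\]
converge in law in $C([0,T]^2;\R^d)$, and the limit does not depend on $p_1$.
\end{corollary}

The proof of uniqueness requires one more lemma. It splits a field into a small part and a part that can be absorbed in the noise. Given $\lambda$, set
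\[
N_p(\Theta)=\sup_R\frac{\Vert\Theta(R)\Vert_p}{|R|^{1/2}+\lambda^{1/2}|R|}.
\]

\begin{lemma}\label{lem:cross}
There are linear maps $\cQ$ and $\cU$ on the fields vanishing outside $\Pi$ such that $\Theta=\cQ\Theta+\I\cU\Theta$ and
\[
\sup_z\Vert\cU\Theta_z\Vert_p\lesssim\lambda^{1/2}N_p(\Theta),\qquad\lambda^{1/2}\sup_z\Vert\cQ\Theta_z\Vert_p+\br{\cQ\Theta}_p\lesssim\lambda^\ve N_p(\Theta).
\]
\end{lemma}

\begin{proof}
Let $m=\lceil1/\ve\rceil$ and $r_i=\lambda^{-i/m}$ for $0\leq i\leq m$. Set $E^1_i\Theta_{s,t}=r_i^{-1}\int_0^{r_i}\Theta_{s-r,t}\dd r$, define $E^2_i$ likewise in $t$, and put $E^1_{-1}=0$. These operators preserve adaptedness. Let
\begin{align*}
\mathcal P&=\sum_{i=0}^m(E^1_i-E^1_{i-1})E^2_{m-i},\\
\cQ=1-\mathcal P&=(1-E^1_m)+\sum_{i=0}^m(E_i^1-E^1_{i-1})(1-E^2_{m-i}),
\end{align*}
and $\cU=\partial_s\partial_t\mathcal P$. For $i+j\leq m$ we have $\partial_s\partial_tE^1_iE^2_j\Theta_z=\Theta(R)/|R|$, where $R$ is a rectangle of area $r_ir_j\geq1/\lambda$. This gives the bound on $\cU\Theta$.

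For $i\geq1$ write $E^1_i-E^1_{i-1}=(1-E^1_{i-1})-(1-E^1_i)$. Since $\Theta$ vanishes on the axes, $\cQ\Theta_z$ is then a combination of boundedly many averages of increments $\Theta(R)$ with $|R|\leq T\lambda^{1/m-1}$. Hence $\Vert\cQ\Theta_z\Vert_p\lesssim\lambda^{\ve-1/2}N_p(\Theta)$. This also gives the required bound on $(\cQ\Theta)(R)$ when $|R|\geq1/\lambda$. When $|R|\leq1/\lambda$, we use instead that $\cQ$ is the convolution with a measure of bounded total variation.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:main}]
We use the following standard fact. If $u$ is measurable and adapted, then
\begin{align}\label{eq:Pinsker}
\Vert\mathrm{Law}(W+\I u)-\mathrm{Law}(W)\Vert_{TV}^2\lesssim\E\int_\Pi|u|^2\dd z.
\end{align}
To see this, stop $u$ in the variable $s$ when its energy reaches $n$, apply Girsanov's theorem and Pinsker's inequality, and let $n\to\infty$.

(1) Let $g=S_\lambda b$. Starting from $\Theta^0=0$, define
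\[
Y^k=X-\cQ\Theta^k,\qquad\Theta^{k+1}=\phi-\I[g(Y^k)].
\]
We claim that for all $k\geq0$ and all $p$, with constants depending also on $k$,
\begin{align}\label{eq:Picard}
N_p(\Theta^{k+1}-\Theta^k)\lesssim\lambda^{-(1+\kappa)/2-k\ve}.
\end{align}
For $k=0$ we use \eqref{eq:phi} and Proposition \ref{prop:weighted} with $Y=0$ and $Z=1$:
\[
\Vert\Theta^1(R)\Vert_p\lesssim\sum_{\mu>\lambda}\mu^{6\ve-\kappa}\big(\mu^{-1/2}|R|^{1/2}+|R|\big)\lesssim\lambda^{-(1+\kappa)/2}\big(|R|^{1/2}+\lambda^{1/2}|R|\big).
\]
Assume \eqref{eq:Picard} for all indices less than $k$. Put $Z=\cQ(\Theta^k-\Theta^{k-1})$ and $Y^{(r)}=-\cQ\Theta^{k-1}-rZ$. Then
\[
\Theta^{k+1}-\Theta^k=\sum_{\mu\leq\lambda}\int_0^1\I\big[\nabla b_\mu(X+Y^{(r)})Z\big]\dd r.
\]
Let $n=N_{6p}(\Theta^k-\Theta^{k-1})$. By Lemma \ref{lem:cross}, $\Vert Z_z\Vert_{6p}\lesssim\lambda^{\ve-1/2}n$ and $\br Z_{6p}\lesssim\lambda^\ve n$. By the same lemma and the induction hypothesis, $\br{Y^{(r)}}_{p'}\lesssim\lambda^{-1/2}\leq\mu^{-1/2}$ for all $p'$.

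For $\mu\leq\lambda^{1/5}$ we use only $\Vert\nabla b_\mu\Vert_\infty\lesssim\mu^{5/2}$. These terms contribute $O(\lambda^{\ve-1/2}n)$ to $N_p(\Theta^{k+1}-\Theta^k)$. By Proposition \ref{prop:weighted}, the remaining terms contribute at most a constant times
\[
\sum_{\lambda^{1/5}<\mu\leq\lambda}\mu^{5/2-\kappa}\,\mu^{6\ve-2}\,\mu^{-1/2}\lambda^\ve n=\sum_{\lambda^{1/5}<\mu\leq\lambda}\mu^{-14\ve}\lambda^\ve n\lesssim\lambda^{-\ve}n.
\]
This proves \eqref{eq:Picard}.

Now fix $k$ with $(k-1)\ve\geq3$. Since $\cQ\Theta^k=\Theta^k-\I\cU\Theta^k$, we have
\[
Y^k=\widetilde W+\I[g(Y^k)],\qquad\widetilde W=W+\I u,\qquad u=\cU\Theta^k+g(Y^{k-1})-g(Y^k).
\]
By \eqref{eq:Picard}, Lemma \ref{lem:cross} and the bound $\Vert\nabla g\Vert_\infty\lesssim\lambda^{5/2}$, we get $\sup_{z\in\Pi}\Vert u_z\Vert_2\lesssim\lambda^{-\kappa/2}$.

As $g$ is Lipschitz, the equation $y=w+\I[g(y)]$ has a unique solution $y=\Phi(w)$ for each continuous $w$, and $\Phi$ is continuous. Thus $Y^k=\Phi(\widetilde W)$ and $X^\lambda=\Phi(W)$. By \eqref{eq:Pinsker}, the laws of $(\widetilde W,Y^k)$ and $(W,X^\lambda)$ are at total variation distance $O(\lambda^{-\kappa/2})$. On the other hand $\E\Vert\widetilde W-W\Vert_\infty\lesssim\lambda^{-\kappa/2}$, and Kolmogorov's criterion gives
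\[
\E\Vert X-Y^k\Vert_\infty\lesssim\br{\cQ\Theta^k}_6\lesssim\lambda^{-1/2}.
\]
This proves (1).

(2) Let $V^n$ be built from $S_{2^n}v$ as in \eqref{eq:V}. Let $X^n$ be the classical solution with drift $b^n=-\nabla V^n+S_{2^n}b^0$. By Girsanov's theorem, its law has a density with respect to the law of the solution with drift $-\nabla V^n$, and these densities are bounded in $L^2$. By Proposition \ref{prop:Davie}, $X^n$ satisfies \eqref{eq:Davie} uniformly in $n$. By \eqref{eq:blocks} and Kolmogorov's criterion, the sequence $(W,X^n)$ is tight.

Let $(W,X)$ be a limit point in law, equipped with its natural filtration. Independence is preserved under weak limits, so $W$ is a Brownian sheet for this filtration. The integral in \eqref{eq:Davie} is a bounded continuous function of the path, so $X$ satisfies \eqref{eq:Davie}. For $-3/2<\alpha'<\alpha$, \eqref{eq:blocks} gives
\[
\big\Vert X^n_z-W_z-\I[S_\lambda b(X^n)](z)\big\Vert_2\lesssim\Vert b^n-S_\lambda b\Vert_{\C^{\alpha'}}.
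\]
Since $b^n\to b$ in $\C^{\alpha'}$, letting $n\to\infty$ and then $\lambda\to\infty$ shows that $(W,X)$ is a solution.

The constants in \eqref{eq:Davie}, and hence those in (1), are uniform on bounded sets of $v$ and $b^0$. Combining (1) with \eqref{eq:Pinsker} for $u=S_\lambda(\tilde b-b)(\tilde X^\lambda)$, we obtain
\[
\mathsf d\big((W,X),(W,\tilde X)\big)\lesssim\lambda^{-\kappa/2}+\lambda^{3/2}\Vert b-\tilde b\Vert_{\C^\alpha}.
\]
It remains to optimise over $\lambda$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corol:scalar}]
The spectrum of $b-S_1b$ stays away from the origin. Hence $b=-v'+S_1b$, where $v\in B^{\alpha+1}_{\infty,\infty}$ and $S_1b\in L^\infty$ depend linearly and continuously on $b$. We apply Theorem \ref{theo:main} with $\theta=0$. The stated change of variables turns the damped equation into \eqref{eq:main} with drift $(st)^{-1/2}b((st)^{-1/2}x)$. This is the case $\theta=1/2$.
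\end{proof}

\begin{proof}[Proof of Corollary \ref{corol:constant}]
We may take $x_0=0$. Let $\tilde b$ be a bounded function that agrees with $b$ on the ball of radius $2r$, and put $\tilde b^n=\tilde b*p_n$. For $a\in(0,1)$ let $L_a=[0,T]^2\setminus[a,T]^2$. Let $X^{n,a}$ solve the equation with drift $\tilde b^n$ on $L_a$ and $b^n$ on $[a,T]^2$. For large $n$ we have $X^{n,a}=X^n$ on the event
\[
\Big\{\sup_{L_a}|W|+aT\Vert\tilde b\Vert_\infty<r\Big\},
\]
whose probability tends to $1$ as $a\to0$. It therefore suffices to treat $X^{n,a}$ for fixed $a$.

Let $\hat X^n$ solve the equation with drift $0$ on $L_a$ and $b^n$ on $[a,T]^2$. By Theorem \ref{theo:main} and scaling, $(W,\hat X^n)$ converges in law to a limit that does not depend on $p_1$. By Girsanov's theorem,
\[
\E F(X^{n,a})=\E[F(\hat X^n)\mathcal E_n]
\]
for bounded continuous $F$, where $\mathcal E_n$ is the stochastic exponential of $\int_{L_a}\tilde b^n(W)\cdot\dd W$. The variables $\mathcal E_n$ converge in $L^1$ to the corresponding functional of $W$ built from $\tilde b$. Approximating this functional in $L^1$ by bounded continuous functions of $W$ completes the proof.
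\end{proof}

\subsection{On the optimality of the exponent}
In this subsection $d=2$ and $b(x)=(b^1(x^1),b^2(x^1))$ is time-independent. We do not know whether the exponent $-3/2$ is also optimal for gradient drifts.

\begin{prop}\label{prop:sharp}
If such a drift belongs to $\C^\alpha$ for some $\alpha>-3/2$, then $X^\lambda$ converges in law. On the other hand, there is such a drift, belonging to $\C^\alpha$ for every $\alpha<-3/2$, for which $|X^\lambda_{T,T}|\to\infty$ in probability along a subsequence.
\end{prop}

\begin{proof}
Let $\alpha>-3/2$. The first component $X^{\lambda,1}$ is independent of $W^2$ and converges in law by Corollary \ref{corol:scalar}. As in the proof of Theorem \ref{theo:main} (2), it satisfies \eqref{eq:Davie} uniformly in $\lambda$. Hence
\[
\E\big\Vert\I[(S_\lambda-S_\mu)b^2(X^{\lambda,1})]\big\Vert_\infty\lesssim\mu^{-\kappa},\qquad\mu\leq\lambda.
\]
For fixed $\mu$, $\I[S_\mu b^2(\cdot)]$ is a continuous function of the path. The first claim follows.

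For the second claim, fix $\kappa\in(0,1/2)$. Let $X$ solve the scalar equation with $\theta=0$ and $v(x)=a\cos(\lambda x)$, where $a=\lambda^{1/2-\kappa}$. The results of Section \ref{sec:Davie} hold uniformly in $\lambda$. Lemma \ref{lem:line} gives $\sg{DU}\lesssim a$. Expanding $x$ up to the index $\lambda^{10}$ and using \eqref{eq:Schauder}, it also gives $\Vert U'(x)[x]\Vert_{L^p(\gamma_s)}\lesssim a\log\lambda$. By \eqref{eq:divDU} and Proposition \ref{prop:transfer} with $\eta=DU$,
\begin{align}\label{eq:reson}
\Big\Vert a\lambda^2\int_\Pi\cos(\lambda X_z)\dd z+\int_1^T|DU(\bX_s)|^2\dd s\Big\Vert_2\lesssim a\log\lambda=o(a^2).
\end{align}

Since $D_tU$ is constant for $t\in[0,1]$, It\^o's formula under $\gamma_s$ gives
\[
\frac{|DU|}a\geq\Big|\lambda\int_1^T\sin(\lambda x_t)\frac{\dd t}t\Big|=\Big|\frac2s\int_1^T\cos(\lambda x_t)\frac{\dd x_t}t\Big|+O(\lambda^{-1}).
\]
The bracket of this stochastic integral converges in probability to a positive constant. The integral therefore converges in law to a non-degenerate Gaussian variable. By \eqref{eq:tr1}, for all $s$ and all $\delta>0$,
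\[
\limsup_{\lambda\to\infty}\Pb\big(|DU(\bX_s)|\leq\delta a\big)\lesssim\delta^{1/q}.
\]
Integrating in $s$ and using Markov's inequality, we get
\[
\limsup_{\lambda\to\infty}\Pb\Big(\int_1^T|DU(\bX_s)|^2\dd s\leq\tfrac12(T-1)\delta^2a^2\Big)\lesssim\delta^{1/q}.
\]
As $\lambda^{3/2+2\kappa}=\lambda^\kappa a^{-2}\cdot a\lambda^2$, this and \eqref{eq:reson} show that
\begin{align}\label{eq:diverge}
\lambda^{3/2+2\kappa}\int_\Pi\cos(\lambda X_z)\dd z\longrightarrow-\infty\quad\text{in probability.}
\end{align}
By Girsanov's theorem, \eqref{eq:diverge} remains true if a fixed bounded function is added to the drift of $X$.

Finally, let $\kappa_j=1/(4j)$ and
\[
b(x)=\sum_{j\geq1}\Big(\lambda_j^{3/2-\kappa_j}\sin(\lambda_jx^1),\ \lambda_j^{3/2+2\kappa_j}\cos(\lambda_jx^1)\Big),
\]
where $(\lambda_j)$ is an increasing dyadic sequence. Then $b\in\C^\alpha$ for all $\alpha<-3/2$, and $S_{\lambda_j}b$ is the $j$-th partial sum. Once $\lambda_1,\dots,\lambda_{j-1}$ are chosen, the first $j-1$ terms form a fixed bounded function. By \eqref{eq:diverge} we can therefore choose $\lambda_j$ so large that the second component of $X^{\lambda_j}_{T,T}$ is less than $-j$ with probability at least $1-1/j$.
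\end{proof}

\end{document}
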